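\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^{n}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\numberwithin{equation}{section}

\begin{document}
\title{Heisenberg tangents and the absence of good parameterizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A basic problem in geometric measure theory is to decide when a space that resembles a model under magnification can be parameterized by that model. For Euclidean models, Bate proved that finite measure, positive lower density and flat tangents are enough. Antonelli, Le Donne and Merlo conjectured an analogue for Carnot groups. We show that it fails in every Heisenberg group $\Hn$. On any closed contact manifold of dimension $2n+1$ we construct a geodesic, Ahlfors regular distance whose blow-ups converge to $\Hn$ uniformly at all points, and for which every Lipschitz image of a subset of $\Hn$ is a null set. The distance is a limit of sub-Riemannian distances whose oscillations are not square summable, and we prove that square summability restores bi-Lipschitz rectifiability. We also show that contact sub-Riemannian manifolds satisfy no systolic inequality.
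\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Lipschitz or bi-Lipschitz parameterization allows one to transfer analysis from a model space to a rough one. It is rarely given in advance. What one usually knows is that the rough space looks like the model at small scales, and the problem is to assemble these local pictures into a map.

The first result of this kind is due to Reifenberg \cite{Re}, who obtained bi-H\"older parameterizations of sets that are close to planes at all points and scales. Toro \cite{To} and David and Toro \cite{DT} showed that the parameterization is bi-Lipschitz when the squares of the errors are summable over the scales. Merhej \cite{M1,M2} expressed this condition through the tangent planes themselves.

\begin{theorem}[see \cite{M2}, Theorem 1.2]\label{merhej}
Let $E$ be an Ahlfors regular, $m$-rectifiable subset of the Euclidean ball $B_2(0)$. Assume that $0\in E$ and that $E$ satisfies a $2$-Poincar\'e inequality for the tangential gradient. Let $\alpha(x,r)$ be the $L^2$ mean oscillation, over $E\cap B_r(x)$, of the orthogonal projection onto the tangent plane. If $\int_0^1\alpha(x,r)^2\,\frac{dr}{r}$ is small enough for all $x\in E\cap B_1(0)$, then a neighborhood of $0$ in $E$ lies in a bi-Lipschitz image of an $m$-plane.
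\end{theorem}

If one is willing to discard a null set and to use countably many maps, no square sum has to be assumed. The heuristic reason is that tilting a plane back and forth by an angle $\eta$ adds area of order $\eta^2$, so that finite area already pays for the sum. In this direction, Azzam \cite{Az} deduced uniform rectifiability from Ahlfors regularity and a Poincar\'e inequality, and Bate proved the following theorem in arbitrary metric spaces.

\begin{theorem}[see \cite{Ba}]\label{bate}
Let $X$ be a complete metric space with $\cH^m(X)<\infty$. Suppose that at almost every point $X$ has positive lower $m$-density and a unique tangent, which is an $m$-dimensional normed space. Then $X$ is $m$-rectifiable.
\end{theorem}

Normed spaces are not the only possible tangents. By a theorem of Le Donne \cite{Le}, if a geodesic space with a doubling measure has unique tangents, then almost all of them are Carnot groups. The corresponding notion of rectifiability, by images of subsets of a Carnot group $\G$, goes back to Pauls \cite{Pa}. Le Donne and Young \cite{LY} proved that a smooth sub-Riemannian manifold with constant tangent $\G$ is bi-Lipschitz $\G$-rectifiable. Di Donato, F\"assler and Orponen \cite{DFO} gave a criterion for metric spaces, which requires compatible local approximations with errors that decay like a power of the scale. Antonelli, Le Donne and Merlo \cite{ALM} characterized bi-Lipschitz $\G$-rectifiability by means of Alberti representations. They did so as a step toward their conjecture that, as in Theorem \ref{bate}, rectifiability is detected by the uniqueness of tangents. The implication at stake is the following.

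\medskip
\noindent\emph{Let $\G$ be a Carnot group of homogeneous dimension $Q$. If a metric measure space has positive and finite $Q$-densities and has $\G$ as its unique tangent almost everywhere, must it be $\G$-rectifiable?}
\medskip

Two earlier examples come close to this question. The hypersurface of Antonelli and Le Donne \cite{AL} is not rectifiable by Carnot groups, but this is because its tangent changes from point to point. The regular distances on $\mathbb{H}^1$ of Le Donne, Li and Rajala \cite{LLR} have no bi-Lipschitz pieces, but they are obtained by inserting shortcuts, and the resulting spaces are Lipschitz images of $\mathbb{H}^1$.

In this paper we answer the question in the negative for the Heisenberg groups. We first need some notation. Let $M$ be a closed connected manifold of dimension $2n+1$ with a contact form $\theta$; the sphere $S^{2n+1}$ will do. Put $Q=2n+2$, and let $\mu$ be the measure given by $\theta\wedge(d\theta)^n/n!$. We work with sub-Riemannian metrics $g$ on $\ker\theta$ that are \emph{compatible} with $\theta$ (Definition \ref{compatible}). All of them have volume measure $\mu$ and tangent $\Hn$. We write $d_g$ for the distance of $g$, and $d_{\mathbb H}$ for the Carnot--Carath\'eodory distance of $\Hn$. Two metrics are \emph{$\eta$-close} if
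\[
e^{-\eta}|v|_g\le |v|_{g'}\le e^{\eta}|v|_g\qquad\text{for all } v\in\ker\theta .
\]

\begin{theorem}\label{main}
There is $\eta_*=\eta_*(n)>0$ with the following property. Let $g_0$ be a compatible metric on $M$, and let $\eta_k\in(0,\eta_*]$ satisfy
\begin{equation}\label{diverge}
\eta_k\to0\qquad\text{and}\qquad\sum_{k=0}^\infty\eta_k^2=\infty .
\end{equation}
Then there are compatible metrics $g_k$, with $g_{k+1}$ $\eta_k$-close to $g_k$, whose distances converge uniformly to a geodesic distance $d$. This distance induces the topology of $M$, and the following hold for $(M,d)$.
\begin{enumerate}[(i)]
\item For every $\epsilon>0$ there is $r_0>0$ such that, for all $x\in M$ and $r\le r_0$, there is a measure-preserving embedding $\Psi:B_r(x)\to\Hn$ with $\Psi(x)=0$, whose image contains the ball of center $0$ and radius $(1-\epsilon)r$, and which satisfies
\[
|d(p,q)-d_{\mathbb H}(\Psi(p),\Psi(q))|\le\epsilon r\qquad\text{for } p,q\in B_r(x).
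\]
\item The measure $\mu$ is concentrated on a purely $1$-unrectifiable set.
\item If $Y$ is a Carnot group of homogeneous dimension $Q$, or any $Q$-regular Poincar\'e space, and $f$ is a Lipschitz map from a subset $A\subset Y$ into $M$, then $\cH^Q(f(A))=0$.
\end{enumerate}
\end{theorem}

By (i), the ratio $\mu(B_r(x))/r^Q$ converges uniformly to a positive constant. Thus $\mu$ is Ahlfors regular and comparable to $\cH^Q$. Also, at \emph{every} point the only pointed measured Gromov--Hausdorff tangent of $(M,d,\mu)$ is $\Hn$ with its standard distance and Haar measure. So the hypotheses of the question hold in their strongest form, while by (iii) even the Lipschitz version of the conclusion fails on every set of positive measure. Taking products gives more groups.

\begin{corollary}\label{product}
Let $\G=\Hn\times\G'$, where $\G'$ is any Carnot group. There is a complete, geodesic, Ahlfors regular space that has $\G$ as its unique tangent at every point, and in which every Lipschitz image of a subset of $\G$ is a null set.
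\end{corollary}

We do not address groups without a Heisenberg factor.

The proof starts from the principle that an oscillation of the tangent structure of size $\eta$ distorts lengths only by about $\eta^2$. We measure the effect by testing on linear functions and examining an averaged symmetric matrix (a different averaged matrix appears in \cite{M2}). The new point is that in $\Hn$ this matrix can have negative trace for an oscillation that preserves volume. We can therefore lengthen all curves by a factor $1+c\eta^2$ at no cost in volume, and the square sum is free to diverge.

It is natural to ask what this mechanism says about smooth metrics. Riemannian volume is lower semicontinuous under uniform convergence of distances (see \cite{Iv}), and on an aspherical manifold it is bounded below in terms of the systole, the least length of a noncontractible loop \cite{Gr}. Tashiro \cite{Ta} proved a systolic inequality for left-invariant metrics on compact quotients of Carnot groups. Both properties fail for general contact metrics. Write $\vol(g)=\cH^Q(M,d_g)$.

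\begin{theorem}\label{volume}
Let $g$ be a compatible metric on $M$ and let $\delta>0$. There is a smooth metric $g'$ on $\ker\theta$, compatible with a positive multiple of $\theta$, such that
\[
\sup_{M\times M}|d_{g'}-d_g|\le\delta\qquad\text{and}\qquad\vol(g')\le\delta .
\]
In particular, if $M$ is not simply connected, the infimum of $\vol(g')/\sys(g')^Q$ over smooth metrics on $\ker\theta$ is zero.
\end{theorem}

Finally, we show that the square sum is exactly what separates our example from rectifiable spaces.

\begin{theorem}\label{optimal}
Let $g_0$ be a compatible metric, and let $\eta_k\in(0,1]$ satisfy $\sum\eta_k^2<\infty$. There are thresholds $\delta_k>0$, each depending only on $g_0,\dots,g_k$ and $\eta_0,\dots,\eta_k$, with the following property. Suppose that for every $k$ the compatible metric $g_{k+1}$ is $\eta_k$-close to $g_k$ and $|d_{g_{k+1}}-d_{g_k}|\le\delta_k$. Then $d_{g_k}$ converges uniformly to a geodesic distance $d$ satisfying (i), and $(M,d)$ is bi-Lipschitz $\Hn$-rectifiable.
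\end{theorem}

The sequence in Theorem \ref{main} can be made to obey any thresholds of this kind, so the convergence of $\sum\eta_k^2$ is the only difference between the two statements.

Several tools in the construction are classical. Adding finitely many fast oscillations one after another is Nash's scheme \cite{Na}. Correcting a test function by oscillating terms comes from the homogenization of Hamilton--Jacobi equations \cite{LPV}. Our oscillating profile is a theta function on a nilmanifold \cite{AT}. A related second order effect, on the measure of vertical curves, appears in the work of Kozhevnikov \cite{Ko}.

Section \ref{pre} collects definitions and two standard lemmas. Theorem \ref{main} and Corollary \ref{product} are proved in Section \ref{secmain}, Theorem \ref{volume} in Section \ref{secvol}, and Theorem \ref{optimal} in Section \ref{secopt}.

\section{Preliminaries}\label{pre}

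We identify $\R^{2n}$ with $\mathbb{C}^n$, and denote by $J$ the multiplication by $i$. The real inner product is $\la\cdot,\cdot\ra$, and $\omega(v,w)=\la Jv,w\ra$. The standard basis is $e_1,\dots,e_{2n}$, with $e_{n+j}=Je_j$. We write $\Sp$ for the group of real matrices preserving $\omega$, $\|\cdot\|$ for the operator norm, and $B_r(x)$ for an open ball. The letter $C$ denotes a constant that depends only on $n$, unless stated otherwise.

\begin{definition}
The \emph{Heisenberg group} $\Hn$ is $\R^{2n}\times\R$ with the product
\[
(z,t)\cdot(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big).
\]
Its left-invariant horizontal vector fields are $X_v=\partial_v+\frac12\omega(z,v)\partial_t$, for $v\in\R^{2n}$. The \emph{standard metric} is $|X_v|=|v|$. The \emph{horizontal gradient} of a function is defined by $\la\nabla\varphi,v\ra=X_v\varphi$.
\end{definition}

We have $[X_v,X_w]=\omega(v,w)\partial_t$. The fields $X_v$ span the kernel of $\theta_0=\frac12\omega(z,dz)-dt$, and $d\theta_0=\omega$. For $L\in\Sp$, the map $(z,t)\mapsto(Lz,t)$ is an automorphism that preserves $\theta_0$ and sends $X_v$ to $X_{Lv}$.

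By Darboux's theorem (see \cite{Ge}), $M$ is covered by charts in which $\theta=\theta_0$. We call them \emph{Darboux charts}. In such a chart $\mu$ is Lebesgue measure.

\begin{definition}\label{compatible}
A smooth inner product $g$ on $\ker\theta$ is \emph{compatible} with $\theta$ if, at each point, $\ker\theta$ has a $g$-orthonormal basis that is symplectic for $d\theta$. The distance $d_g(x,y)$ is the least $g$-length of a curve tangent to $\ker\theta$ that joins $x$ to $y$.
\end{definition}

Compatible metrics always exist. The distance $d_g$ is geodesic and induces the topology of $M$. In a Darboux chart, $g$ is compatible exactly when its matrix $G$ in the basis $(X_{e_a})$ belongs to $\Sp$. A \emph{frame} for $g$ is a smooth $\Sp$-valued function $F$ such that the fields $X_{Fe_a}$ are $g$-orthonormal; one example is $F=G^{-1/2}$. The dual norm of the differential of a function $\varphi$ is then
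\[
|\nabla\varphi|_g=|F^{T}\nabla\varphi| .
\]
The eigenvalues of one compatible metric with respect to another come in reciprocal pairs.

\begin{lemma}\label{chart}
Let $g$ be compatible and $0<\epsilon\le\frac12$. For all sufficiently small $\sigma>0$ and all $x\in M$, the $d_g$-ball of center $x$ and radius $\sigma$ carries a Darboux chart $\Psi$ with $\Psi(x)=0$ and
\[
e^{-\epsilon}d_g(p,q)\le d_{\mathbb H}(\Psi(p),\Psi(q))\le e^{\epsilon}d_g(p,q),
\]
whose image contains the ball of center $0$ and radius $e^{-\epsilon}\sigma$.
\end{lemma}

\begin{proof}
After a linear symplectic change of a Darboux chart, $g$ is standard at a given point, and hence $\epsilon$-close to the standard metric nearby. Finitely many such charts cover $M$. If $\sigma$ is small, every closed ball of radius $10\sigma$ lies in one of them, and a left translation moves its center to $0$. For either metric, geodesics between points of the ball of radius $\sigma$ stay inside the chart. The lemma follows by comparing lengths.
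\end{proof}

In particular, the Hausdorff measure $\cH^Q$ of $d_g$ equals $\mu$ times a constant that depends only on $n$.

\begin{lemma}\label{smooth}
Let $g$ be compatible, $x\in M$ and $\delta>0$. There is $\varphi\in C^\infty(M)$ with $|\varphi-d_g(x,\cdot)|\le\delta$ and $|\nabla\varphi|_g\le1$.
\end{lemma}

\begin{proof}
The function $u=d_g(x,\cdot)$ satisfies $|\nabla u|_g\le1$ almost everywhere, in the sense of distributions. In a Darboux chart, convolution on the left with an approximate identity commutes with the fields $X_v$. Since $g$ is continuous, the regularizations $u_s$ converge to $u$ and satisfy $|\nabla u_s|_g\le1+o(1)$, locally uniformly. Patch them with a partition of unity $(\zeta_i)$. The extra term $\sum_i(u_{i,s}-u)\nabla\zeta_i$ in the gradient tends to $0$ uniformly. It remains to divide by a constant slightly larger than $1$.
\end{proof}

We now turn to the notions from metric geometry.

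\begin{definition}
Let $\G$ be a Carnot group of homogeneous dimension $s$. A metric space is \emph{(bi-Lipschitz) $\G$-rectifiable} if $\cH^s$-almost all of it is covered by countably many (bi-)Lipschitz images of subsets of $\G$. A set is \emph{purely $1$-unrectifiable} if it meets every Lipschitz image of a subset of $\R$ in an $\cH^1$-null set.
\end{definition}

By a theorem of Kirchheim \cite{Ki}, a compact metric space $E$ is purely $1$-unrectifiable provided that every compact $K\subset[0,1]$ admitting a bi-Lipschitz embedding into $E$ has Lebesgue measure $|K|=0$.

\begin{definition}
A measure $\nu$ on a metric space $Y$ is \emph{Ahlfors $s$-regular} if $\nu(B_r(y))$ is comparable to $r^s$ for all $y\in Y$ and $0<r\le1$. We call $Y$ an \emph{$s$-regular Poincar\'e space} if it is complete and separable, and carries such a measure $\nu$ for which there are $p,\lambda,C_P\in[1,\infty)$ with
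\begin{equation}\label{PI}
\frac1{\nu(B)}\int_B|\varphi-\varphi_B|\,d\nu\le C_P\,r\Big(\frac1{\nu(\lambda B)}\int_{\lambda B}\rho^p\,d\nu\Big)^{1/p}.
\end{equation}
Here $B$ is any ball of radius $r\le1$, $\varphi$ is any Lipschitz function, $\varphi_B$ is its average on $B$, and $\rho$ is any \emph{upper gradient} of $\varphi$: a Borel function whose integral over each rectifiable curve bounds the change of $\varphi$ between the endpoints.
\end{definition}

A Carnot group of homogeneous dimension $s$ is an $s$-regular Poincar\'e space, by Jerison's theorem \cite{Je}.

\section{A purely unrectifiable distance on $M$}\label{secmain}

We start with three lemmas that concern $\Hn$ alone. The first provides the oscillating profile. Let $\Gamma=(2\mathbb{Z})^{2n}\times\mathbb{Z}$, a cocompact subgroup of $\Hn$.

\begin{lemma}\label{theta}
There are smooth maps $u_F:\Hn\to\R^{2n}$, depending smoothly on $F\in\Sp$ and invariant under left translations by $\Gamma$, with the following properties. Define matrices $D=D_F(p)$ and $S=S_F(p)$ by
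\[
Dv=X_{Fv}u_F(p),\qquad S=\tfrac12(D+D^T),
\]
and for $\xi\in\R^{2n}$ put
\begin{equation}\label{V}
V_F(p,\xi)=|D^T\xi|^2-4\la S\xi,D^T\xi\ra+2|S\xi|^2 .
\end{equation}
Then:
\begin{enumerate}[(a)]
\item $SJ=-JS$, and so $e^{aS}\in\Sp$ for every $a\in\R$.
\item $V_F((z,t),\xi)$ does not depend on $t$, and it is $(2\mathbb{Z})^{2n}$-periodic in $z$.
\item The trace of the quadratic form $V_F(p,\cdot)$ is nonpositive, and it is not identically zero as a function of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h^0(z,t)=\exp(2\pi it-\frac\pi2|z|^2)$. Direct differentiation gives
\[
X_vh^0=-\pi\big(\la z,v\ra-i\la Jz,v\ra\big)h^0,
\]
and therefore $X_{Jv}h^0=-iX_vh^0$. Set
\[
h_F(z,t)=\sum_{m\in(2\mathbb{Z})^{2n}}h^0\big(F^{-1}(z-m),\,t-\tfrac12\omega(m,z)\big).
\]
The series converges locally uniformly with all its derivatives in $(F,z,t)$. Each term is the composition of $h^0$ with the automorphism defined by $F^{-1}$ and with the left translation by $(m,0)^{-1}$. Hence
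\begin{equation}\label{anti}
X_{FJv}h_F=-iX_{Fv}h_F .
\end{equation}
Since $h^0$ has period $1$ in $t$, a left translation by an element of $\Gamma$ permutes the terms. So $h_F$ is $\Gamma$-invariant. We take $u_F=h_F\,e_1\in\mathbb{C}^n$.

By \eqref{anti}, $DJ=-JD$. Transposing gives $D^TJ=-JD^T$, and (a) follows.

Next, $h_F(z,t)=e^{2\pi it}h_F(z,0)$, so $D(z,t)=e^{2\pi tJ}D(z,0)$. Since $D^T$ anticommutes with $J$, we also have $D(z,t)^T=e^{2\pi tJ}D(z,0)^T$. Thus changing $t$ applies the same rotation to $D^T\xi$ and to $S\xi$, and does not change \eqref{V}. Together with $\Gamma$-invariance, this proves (b).

Write $D^T=S+\Lambda$, with $\Lambda$ antisymmetric. Using Frobenius norms, the trace of $V_F(p,\cdot)$ is
\[
\big(|S|^2+|\Lambda|^2\big)-4|S|^2+2|S|^2=|\Lambda|^2-|S|^2=-\tr(D^2).
\]
Put $b_j=X_{Fe_j}h_F$ for $1\le j\le n$. In complex coordinates, $Dv=(\sum_jb_j\bar v_j)e_1$, and so $D^2v=b_1(\sum_j\bar b_jv_j)e_1$. The real trace of this map is $2|b_1|^2\geq 0$. If $b_1$ vanished identically, then by \eqref{anti} both $X_{Fe_1}h_F$ and $X_{FJe_1}h_F$ would vanish, and taking the commutator would give $\partial_th_F=0$. This is impossible, because $\partial_th_F=2\pi ih_F$ and $h_F(0)>0$.
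\end{proof}

\begin{remark}
The matrix $D$ has trace zero. For a periodic divergence-free vector field on Euclidean space, integration by parts shows that $\tr(D^2)$ has mean zero. Property (c) is possible only because the fields $X_v$ do not commute.
\end{remark}

From now on we write $V_F(z,\xi)$. For $T>0$ and $R\in U(n)$, let
\[
q_F(\xi)=\max_{z}\frac1T\int_0^TV_F(z+sF\xi,\xi)\,ds,\qquad q^R_F(\xi)=q_{R^{-1}FR}(R^{-1}\xi).
\]
These functions are continuous in $(F,\xi)$. The next lemma turns the negative trace into a gain in every direction.

\begin{lemma}\label{rotations}
There are $T>0$, $\tau\in(0,\frac1{10})$ and $R_1,\dots,R_N\in U(n)$, depending only on $n$, such that
\[
\sum_{j=1}^Nq^{R_j}_{F_j}(\xi_j)\le-2
\]
whenever $\|F_j-I\|\le\tau$ for all $j$, and $\xi_1,\dots,\xi_N$ lie within $\tau$ of one unit vector.
\end{lemma}

\begin{proof}
If the coordinates of $\xi$ are rationally independent, the linear flow in the direction $\xi$ on the torus is uniquely ergodic. Hence, as $T\to\infty$, $q_I(\xi)$ converges to the mean of $V_I(\cdot,\xi)$ over the torus. This applies to almost every unit vector $\xi$. The integral of that mean over the unit sphere is negative, by Lemma \ref{theta}(c). By dominated convergence we can fix $T$ so that the average of $q_I$ over the unit sphere is a negative number $-\gamma$.

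Since $U(n)$ acts transitively on the sphere, $\int_{U(n)}q_I(R^{-1}\xi)\,dR=-\gamma$ for every unit $\xi$. The integrands form an equicontinuous family. Approximating Haar measure by the average of $N$ point masses, with $N$ large, we get
\[
\sum_{j=1}^Nq_I(R_j^{-1}\xi)\le-\frac{N\gamma}2\le-3\qquad\text{for all unit }\xi .
\]
The existence of $\tau$ follows from uniform continuity.
\end{proof}

We fix these data. The third lemma describes the effect of one fast oscillation, of amplitude $a$, on a metric and on a family of test functions.

\begin{lemma}\label{one}
There is $C_1=C_1(n)\ge1$ with the following property. Let $\Omega\subset\Hn$ be open, and let $F:\Omega\to\Sp$ be smooth with $\|F-I\|\le\tau$. Let $R\in U(n)$, $\kappa>0$, and $a\in C_c^\infty(\Omega)$ with $0\le a\le1$. Let $\mathcal F$ be a finite family of smooth functions with $|F^T\nabla\varphi|\le2$.

Then there is a smooth $F'=Fe^{A}:\Omega\to\Sp$, where $A$ is symmetric and $\|A\|\le C_1a$, and for each $\varphi\in\mathcal F$ there is a smooth $\varphi'$, equal to $\varphi$ where $a=0$, such that $|\varphi'-\varphi|\le\kappa$ and the vectors $\xi=F^T\nabla\varphi$ and $\xi'=F'^{\,T}\nabla\varphi'$ satisfy
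\begin{align}
|\xi'-\xi|&\le C_1a+\kappa,\label{first}\\
|\xi'|^2&\le|\xi|^2+a^2q_F^R(\xi)+C_1a^3+\kappa.\label{second}
\end{align}
\end{lemma}

\begin{proof}
In the coordinates $(R^{-1}z,t)$, the same metric has the frame $R^{-1}FR$, and $\xi$ becomes $R^{-1}\xi$. So we may assume that $R=I$. Define
\[
w_F(z,\xi)=\frac12\int_0^T\Big(1-\frac sT\Big)V_F(z+sF\xi,\xi)\,ds .
\]
This function is smooth in all variables and periodic in $z$. Integration by parts in $s$ gives
\begin{equation}\label{cob}
V_F(z,\xi)+2\la F\xi,\nabla_zw_F(z,\xi)\ra=\frac1T\int_0^TV_F(z+sF\xi,\xi)\,ds\le q_F(\xi).
\end{equation}

For $r>0$ and $p=(z,t)$, put $p_r=(z/r,t/r^2)$. With $a$, $F$ and $\xi$ evaluated at $p$, set
\begin{align*}
F'(p)&=F\exp\big(-aS_F(p_r)\big),\\
\varphi'(p)&=\varphi(p)+ra\,\la\xi,u_F(p_r)\ra+ra^2\,w_F(z/r,\xi).
\end{align*}
By Lemma \ref{theta}(a), $F'$ takes values in $\Sp$. By periodicity, $u_F$, $w_F$ and their derivatives with respect to $X_v$, $F$ and $\xi$ are bounded by constants depending only on $n$, for $\|F-I\|\le\tau$ and $|\xi|\le2$. In particular $|\varphi'-\varphi|\le Cr$.

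Now differentiate $\varphi'$. The derivatives that fall on $a$, $F$ or $\xi$ contribute $O(r)$, with a constant that depends on the data but not on $r$. Those that fall on $p_r$ produce a factor $1/r$. Therefore
\[
\xi'=e^{-aS}\big(\xi+aD^T\xi+a^2y\big)+O(r),\qquad y=F^T\nabla_zw_F(z/r,\xi),
\]
where $D$ and $S$ are evaluated at $p_r$. This gives \eqref{first} for small $r$.

Next, use $e^{-2aS}=I-2aS+2a^2S^2+O(a^3)$ to expand $|\xi'|^2$. The term of first order in $a$ is $2\la D^T\xi,\xi\ra-2\la S\xi,\xi\ra=0$. The coefficient of $a^2$ is
\[
|D^T\xi|^2-4\la S\xi,D^T\xi\ra+2|S\xi|^2+2\la\xi,y\ra,
\]
which is at most $q_F(\xi)$ by \eqref{V} and \eqref{cob}. The remainder is at most $Ca^3+O(r)$. Since $\mathcal F$ is finite, one small $r$ works for all $\varphi\in\mathcal F$.
\end{proof}

We now return to $M$ and combine finitely many oscillations. The next theorem is the core of the paper. With $\psi\equiv1$, it says that all distances can be increased by a factor $1+c\eta^2$, up to an arbitrarily small additive error, without changing the volume form.

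\begin{theorem}\label{step}
There are $\eta_*,c_0\in(0,1)$, depending only on $n$, such that the following holds. Let $g$ be compatible, $0<\eta\le\eta_*$, $\delta>0$, and let $\psi:M\to[0,1]$ be smooth. Then there is a compatible metric $g'$, $\eta$-close to $g$ and equal to $g$ where $\psi=0$, such that for all $x,y\in M$ there is $\varphi\in C^\infty(M)$ with
\begin{equation}\label{calib}
\varphi(y)-\varphi(x)\ge d_g(x,y)-\delta\qquad\text{and}\qquad|\nabla\varphi|_{g'}\le1-c_0\eta^2\psi^2 .
\end{equation}
In particular, $d_{g'}\ge d_g-\delta$.
\end{theorem}

\begin{proof}
Put
\[
\eta_*=\frac{\tau}{16},\qquad C_2=(2n+2)NC_1,\qquad\beta=\frac{\eta}{C_2},\qquad c_0=\frac1{2C_2^2}.
\]
Cover $M$ by domains $\Omega_1,\dots,\Omega_P$ of Darboux charts, in each of which $g$ is $\eta_*$-close to the standard metric. Since $M$ has covering dimension $2n+1$, we may refine the cover so that no point lies in more than $2n+2$ of the sets. Choose $\chi_i\in C_c^\infty(\Omega_i)$ with $\chi_i\ge0$ and $\sum\chi_i^2=1$.

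Take a finite $\frac{\delta}{10}$-dense subset of $(M,d_g)$, and apply Lemma \ref{smooth} to each of its points, with $\frac\delta{10}$ in place of $\delta$. We obtain a finite family $\mathcal F$ of functions with $|\nabla\varphi|_g\le1$. For any $x,y\in M$, one of them satisfies
\begin{equation}\label{net}
\varphi(y)-\varphi(x)\ge d_g(x,y)-\tfrac{\delta}2 .
\end{equation}

Fix $\kappa>0$ with $PN\kappa\le\tau/16$. We treat the charts one after another. On reaching $\Omega_i$, we take the frame $G^{-1/2}$ of the current metric and apply Lemma \ref{one} $N$ times in succession, with $a=\beta\psi\chi_i$ and $R=R_1,\dots,R_N$. Each application replaces the frame, hence the metric, and the family $\mathcal F$. The changes are compactly supported in $\Omega_i$, and the metric stays compatible.

Let us check inductively that the lemma applies. At a given point, at most $(2n+2)N$ of the operations have $a\ne0$, so the numbers $C_1a$ add up to at most $\eta$. This has three consequences.
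\begin{itemize}
\item The current metric is always $\eta$-close to $g$.
\item The current frame is a product of exponentials of symmetric matrices whose norms add up to at most $2\eta_*$. Hence $\|F-I\|\le e^{2\eta_*}-1\le\tau$.
\item For a given test function, let $s$ be the norm of its current gradient in the current metric. By \eqref{first}, the total variation of $s$ during the process is at most $\eta+PN\kappa\le\tau/8$. In particular $s\le2$.
\end{itemize}

Let $g'$ be the final metric. We claim that the final value of $s$ satisfies
\begin{equation}\label{gain}
s^2\le1-\beta^2\psi^2+PN\kappa
\end{equation}
at every point. If initially $s<1-\tau/4$, then finally $s\le1-\tau/8$, and \eqref{gain} holds because $\beta^2\le\tau/8$.

Otherwise $|s-1|\le3\tau/8$ throughout. Suppose that the point lies in $\Omega_i$, and let $\xi_1,\dots,\xi_N$ be the vectors $F^T\nabla\varphi$ just before each of the $N$ operations there. By \eqref{first}, they lie within $\tau/8$ of $\xi_1$, and so within $\tau$ of $\xi_1/|\xi_1|$. By \eqref{second} and Lemma \ref{rotations}, these operations change $s^2$ by at most
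\[
-2a^2+NC_1a^3+N\kappa\le-\beta^2\psi^2\chi_i^2+N\kappa .
\]
Summing over $i$ proves \eqref{gain}.

From \eqref{gain} we get $s\le(1-\frac12\beta^2\psi^2)(1+PN\kappa)$. Dividing the final test functions by $1+PN\kappa$ gives the second inequality in \eqref{calib}. As $\kappa\to0$, the resulting functions converge uniformly to the initial ones. So for small $\kappa$ the first inequality follows from \eqref{net}.
\end{proof}

The limit will be geodesic because each step leaves a thin network of curves untouched.

\begin{lemma}\label{roads}
Let $g$ be compatible and $\delta>0$. There is a compact set $Z\subset M$ with $\mu(Z)=0$ such that $d_{g'}\le d_g+\delta$ for every smooth metric $g'$ on $\ker\theta$ that equals $g$ on $Z$ and satisfies $|v|_{g'}\le3|v|_g$.
\end{lemma}

\begin{proof}
Take a finite $\frac\delta8$-dense set, and let $Z$ be the union of one $g$-geodesic for each pair of its points. Given $x,y$, choose points $x',y'$ of the set within $\frac\delta8$ of them. Then $d_{g'}(x,y)\le\frac{6\delta}8+d_g(x',y')\le d_g(x,y)+\delta$.
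\end{proof}

Next we pass to the limit. Let $(g_k)$ be compatible metrics, and write $d_k=d_{g_k}$. Consider the following conditions on positive numbers $\sigma_k$ and $\delta_k$:
\begin{enumerate}[(A)]
\item $\sigma_k\le\sigma_{k-1}/2$, and Lemma \ref{chart} holds for $g_k$ with $\epsilon=2^{-k-1}$ and $\sigma=2\sigma_k$;
\item $\delta_k\le\delta_{k-1}/2$, $\delta_k\le2^{-k}\sigma_k$, and $4\delta_k\le d_k(x,y)$ whenever $d_0(x,y)\ge2^{-k}$.
\end{enumerate}
Here and below, conditions involving the index $-1$ are void. Once $g_0,\dots,g_k$ are known, (A) and (B) can be met by taking first $\sigma_k$ and then $\delta_k$ small enough.

\begin{lemma}\label{limit}
Assume (A) and (B). Suppose that $g_{k+1}$ is $\eta_k$-close to $g_k$, where $\eta_k\le1$ and $\eta_k\to0$, and that $|d_{k+1}-d_k|\le\delta_k$. Then $d_k$ converges uniformly to a geodesic distance $d$ that induces the topology of $M$ and satisfies Theorem \ref{main}(i). Moreover,
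\begin{equation}\label{tail}
|d-d_k|\le2\delta_k,
\end{equation}
and
\begin{equation}\label{scale}
|d-d_k|\le2\eta_kd_k+2^{-k}\sigma_{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
Uniform convergence and \eqref{tail} follow from (B). If $x\ne y$, then (B) gives $d(x,y)\ge d_k(x,y)/2>0$ for large $k$. So $d$ is a continuous distance on a compact space, and it induces the topology. Midpoints for $d_k$ subconverge to midpoints for $d$, so $d$ is geodesic.

Since $|d_{k+1}-d_k|\le2\eta_kd_k$ and $|d-d_{k+1}|\le2\delta_{k+1}\le2^{-k}\sigma_{k+1}$, we have \eqref{scale}.

Given a small $r$, choose $k$ with $\sigma_{k+1}<r\le\sigma_k$. Then $k\to\infty$ as $r\to0$. By \eqref{scale}, the $d$-ball $B_r(x)$ lies between the $d_k$-balls of radii $(1\pm o(1))r$, and $|d-d_k|=o(r)$ on it, uniformly in $x$. The Darboux chart given by (A) preserves measure, and so it has all the properties in (i).
\end{proof}

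The last lemma is where the Poincar\'e inequality enters. It upgrades information along curves to information on balls.

\begin{lemma}\label{poincare}
Let $Y$ be an $s$-regular Poincar\'e space, let $A\subset Y$ be closed, and let $f$ be a Lipschitz map from $A$ into a purely $1$-unrectifiable metric space $(E,d)$. If $y\in A$ is a density point of $A$, then
\[
\sup\{d(f(y),f(y')):y'\in A\cap B_r(y)\}=o(r)\qquad\text{as }r\to0 .
\]
\end{lemma}

\begin{proof}
Let $L$ be the Lipschitz constant of $f$, and let $\varphi$ be an $L$-Lipschitz extension to $Y$ of $d(f(y),f(\cdot))$. Let $c$ be a curve in $Y$ parameterized by arc length, and put $K=c^{-1}(A)$. Then $\cH^1(f(c(K)))=0$, so $\varphi(c(K))$ is a null subset of $\R$. By the area formula, $(\varphi\circ c)'=0$ almost everywhere on $K$. Hence $L\mathbf 1_{Y\setminus A}$ is an upper gradient of $\varphi$.

Since $y$ is a density point, \eqref{PI} shows that the mean of $|\varphi-\varphi_B|$ on $B=B_{2r}(y)$ is $o(r)$. Suppose that $|\varphi-\varphi_B|\ge\epsilon r$ at some point of $B_r(y)$, where $\epsilon\le L$. Then $|\varphi-\varphi_B|\ge\epsilon r/2$ on a ball of radius $\epsilon r/2L$ inside $B$. By regularity, this is impossible for fixed $\epsilon$ and small $r$. So the oscillation of $\varphi$ on $B_r(y)$ is $o(r)$.
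\end{proof}

We can now prove the main theorem.

\medskip
\noindent\textbf{\underline{\textit{Proof of Theorem \ref{main}:}}}

\begin{proof}
\textbf{\textit{The construction and (i).}} We define the metrics inductively, together with open sets $U_k$ and numbers $\rho_k>0$. Suppose that $g_0,\dots,g_k$ and $\rho_{k-1}$ are known. Choose an integer power of two $s_k\le1$ with
\begin{equation}\label{sk}
s_k\le s_{k-1}/2\qquad\text{and}\qquad s_k\le2^{-k}\rho_{k-1}.
\end{equation}
Choose $\sigma_k$ and $\delta_k$ satisfying (A), (B) and
\begin{equation}\label{dk}
\delta_k\le2^{-k}s_k .
\end{equation}
Any smaller $\delta_k$ would do as well.

Let $Z_k$ be given by Lemma \ref{roads} for $g_k$ and $\delta_k$. Take an open set $U_k\supset Z_k$ with $\mu(U_k)\le2^{-k}$, and a smooth $\psi_k:M\to[0,1]$ that vanishes on $Z_k$ and such that $1-\psi_k$ has compact support in $U_k$. Let $g_{k+1}$ be given by Theorem \ref{step} for $g_k$, $\eta_k$, $\delta_k$ and $\psi_k$. Finally, choose $\rho_k>0$ so that $\psi_k=1$ on the $\rho_k$-neighborhood of $M\setminus U_k$ for the distance $d_{k+1}$.

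By Theorem \ref{step} and Lemma \ref{roads}, $|d_{k+1}-d_k|\le\delta_k$. Lemma \ref{limit} now gives the distance $d$ and proves (i).

We record what \eqref{calib} says at stage $k$. For all $x,y\in M$ there is a function $\varphi$ such that
\begin{align}
d(x,y)&\le\varphi(y)-\varphi(x)+3\delta_k,\label{c1}\\
|\varphi(p)-\varphi(q)|&\le d(p,q)+2\delta_{k+1}\qquad\text{for all }p,q,\label{c2}
\end{align}
and such that
\begin{equation}\label{c3}
|\varphi(p)-\varphi(q)|\le(1-c_0\eta_k^2)\,d(p,q)+2\delta_{k+1}\qquad\text{if }p\notin U_k\text{ and }d_{k+1}(p,q)<\rho_k .
\end{equation}
These follow from \eqref{tail}, by integrating the gradient bound in \eqref{calib} along a $d_{k+1}$-geodesic from $p$ to $q$. In the case of \eqref{c3}, the geodesic stays where $\psi_k=1$.

\medskip
\textbf{\textit{Proof of (ii).}} The compact sets $E_m=M\setminus\bigcup_{k\ge m}U_k$ satisfy $\mu(M\setminus E_m)\le2^{1-m}$. It is enough to show that each $E_m$ is purely $1$-unrectifiable. Let $K\subset[0,1]$ be compact, and let $\gamma:K\to(E_m,d)$ be $L$-bi-Lipschitz. We must prove that $|K|=0$.

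For each half-open dyadic interval of length $s_k$ that meets $K$, take the closed convex hull of its intersection with $K$. Let $\mathcal I_k$ be the resulting family. It consists of at most $2/s_k$ nonoverlapping intervals, which cover $K$ and have their endpoints in $K$. For $I=[a,b]$, write $d(I)=d(\gamma(a),\gamma(b))$, and put
\[
\ell_k=\sum_{I\in\mathcal I_k}d(I),\qquad t_k=\sum_{I\in\mathcal I_k}|I| .
\]
Then
\begin{equation}\label{bounds}
|K|\le t_k\le1\qquad\text{and}\qquad|K|/L\le\ell_k\le L .
\end{equation}
Each $I\in\mathcal I_k$ is the union of its children in $\mathcal I_{k+1}$ and of the gaps between consecutive children. The total length of all these gaps is $t_k-t_{k+1}$.

Let $k\ge m$ be so large that $(L+2)2^{-k-1}<1$. By \eqref{tail}, \eqref{sk} and \eqref{dk}, the images of the endpoints of a child are at $d_{k+1}$-distance at most $(L+2)s_{k+1}<\rho_k$. They also lie outside $U_k$.

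Fix $I=[a,b]\in\mathcal I_k$, and apply \eqref{c1} to $x=\gamma(a)$ and $y=\gamma(b)$. Split $\varphi(y)-\varphi(x)$ into the increments over the children and over the gaps. Estimate the former by \eqref{c3} and the latter by \eqref{c2}. Summing over $I$, we get
\[
\ell_k\le(1-c_0\eta_k^2)\ell_{k+1}+L(t_k-t_{k+1})+\frac{8\delta_{k+1}}{s_{k+1}}+\frac{6\delta_k}{s_k}.
\]
By \eqref{dk} and \eqref{bounds}, this yields
\[
c_0\eta_k^2\,\frac{|K|}{L}\le(\ell_{k+1}-\ell_k)+L(t_k-t_{k+1})+10\cdot2^{-k}.
\]
The partial sums of the right-hand side are bounded, again by \eqref{bounds}. Since $\sum\eta_k^2=\infty$, we conclude that $|K|=0$.

\medskip
\textbf{\textit{Proof of (iii).}} We prove a more general statement, which we also need for the corollary. Let $\G'$ be a Carnot group of homogeneous dimension $Q'$, possibly trivial. Give $M\times\G'$ the $\ell^2$ product distance, and the product $\tilde\mu$ of $\mu$ with Haar measure. By (i), $\tilde\mu$ is Ahlfors $(Q+Q')$-regular, and so comparable to $\cH^{Q+Q'}$. Let $(Y,\nu)$ be a $(Q+Q')$-regular Poincar\'e space, and let $f=(f_1,f_2):A\to M\times\G'$ be $L$-Lipschitz, where $A\subset Y$. We claim that $\tilde\mu(f(A))=0$.

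Extending $f$ by continuity, we may assume that $A$ is closed. Since $\mu(M\setminus\bigcup_mE_m)=0$, we may replace $A$ by $f_1^{-1}(E_m)$ for a fixed $m$. We may also assume that $A$ lies in a ball $B$ of radius $\frac12$. The points of $A$ that are not density points form an $\cH^{Q+Q'}$-null set, whose image is null.

Let $\epsilon>0$. By Lemma \ref{poincare}, each density point $y$ has a radius $r<\frac1{10}$ such that
\[
f(A\cap B_{5r}(y))\subset B_{\epsilon r}(f_1(y))\times B_{6Lr}(f_2(y)).
\]
The set on the right has measure at most $C'\epsilon^Q\nu(B_r(y))$, with $C'$ independent of $y$ and $\epsilon$. The $5r$-covering theorem now gives $\tilde\mu(f(A))\le C'\epsilon^Q\nu(2B)$. Letting $\epsilon\to0$ proves the claim. The case of trivial $\G'$ is (iii).
\end{proof}

\noindent\textbf{\underline{\textit{Proof of Corollary \ref{product}:}}}

\begin{proof}
Apply Theorem \ref{main} with $\eta_k=\eta_*/\sqrt{k+1}$, and consider $M\times\G'$ as above. It is complete, geodesic and Ahlfors regular. By (i), its unique tangent at every point is $\Hn\times\G'$. The claim just proved, with $Y=\G$, gives the last assertion.
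\end{proof}

\begin{remark}
Taking $Y=M$ in (iii) shows that $(M,d,\mu)$ satisfies no Poincar\'e inequality. By (ii), $\mu$ has no Alberti representation. So the hypothesis on Alberti representations in \cite{ALM} cannot be traded for a hypothesis on tangents.
\end{remark}

\section{The distances on $M$ do not bound its volume from below}\label{secvol}

In Section \ref{secmain} we kept the volume fixed and made curves longer. We now rescale the new metric, so that the gain appears as a loss of volume.

\medskip
\noindent\textbf{\underline{\textit{Proof of Theorem \ref{volume}:}}}

\begin{proof}
Let $\delta'>0$, and let $Z$ be given by Lemma \ref{roads} for $g$ and $\delta'$. Choose a smooth $\psi:M\to[0,1]$ that vanishes on $Z$ and equals $1$ on a set of measure at least $\mu(M)/2$. Apply Theorem \ref{step} with $\eta=\eta_*$ and $\delta'$, and call the resulting metric $\tilde g$. Put
\[
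\lambda=1-c_0\eta_*^2\psi^2,\qquad\hat g=\lambda^2\tilde g .
\]
The functions in \eqref{calib} satisfy $|\nabla\varphi|_{\hat g}\le1$, so $d_{\hat g}\ge d_g-\delta'$. Since $\hat g=g$ on $Z$, Lemma \ref{roads} gives $d_{\hat g}\le d_g+\delta'$.

The metric $\hat g$ is compatible with $\lambda^2\theta$, whose volume measure is $\lambda^Q\mu$. By the observation after Lemma \ref{chart},
\[
\vol(\hat g)\le\tfrac12\big(1+(1-c_0\eta_*^2)^Q\big)\vol(g).
\]
The factor on the right is less than $1$ and depends only on $n$. We may therefore repeat the argument, starting from $\hat g$ and its contact form. Use $\delta'=2^{-j}\delta$ at the $j$-th repetition, $j\ge1$. After finitely many repetitions we reach the required $g'$.

Since $M$ is a compact manifold, there is $\rho>0$ such that every loop of $d_g$-diameter at most $\rho$ is contractible. If $\delta\le\rho/2$, then a noncontractible loop has $d_{g'}$-diameter at least $\rho/2$. Hence $\sys(g')\ge\rho/2$ while $\vol(g')\le\delta$, and the last assertion follows.
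\end{proof}

\section{The divergence condition in Theorem \ref{main} is optimal}\label{secopt}

We now prove Theorem \ref{optimal}. The point is that an oscillation of size $\eta$ which does not shorten distances has mean of size $\eta^2$. This is read off from the eigenvalues of an averaged matrix (compare \cite{M2}). We write $\tr_{g_0}g=\sum_a|E_a|_g^2$, where $(E_a)$ is a $g_0$-orthonormal basis of $\ker\theta$.

\begin{lemma}\label{mean}
There is $C_3=C_3(n)$ with the following property. Let $g_0$ and $g$ be compatible, $0<\eta\le1$, $\kappa>0$, and let $W\subset M$ be a Borel set with $\mu(W)>0$. Then there is $\delta>0$ such that
\[
\int_W\tr_{g_0}g'\,d\mu\le(1+C_3\eta^2+\kappa)\int_W\tr_{g_0}g\,d\mu
\]
for every compatible $g'$ that is $\eta$-close to $g$ and satisfies $d_{g'}\ge d_g-\delta$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for metrics $g'_i$ with $d_{g_i'}\ge d_g-\delta_i$ and $\delta_i\to0$. Write $|v|_{g'_i}=|e^{A_i}v|_g$, where $A_i$ is $g$-symmetric with norm at most $\eta$. Both metrics are compatible, so $\tr A_i=0$. Passing to a subsequence, $A_i\to A$ weakly-$*$ in $L^\infty$, and $\tr A=0$.

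Work in a Darboux chart. Fix $v\ne0$, and identify it with $X_v$. By Taylor expansion,
\[
|v|_{g_i'}\le|v|_g+\frac{g(A_iv,v)}{|v|_g}+C\eta^2|v|_g .
\]
Integrating along the horizontal segment $s\mapsto p\cdot(sv,0)$, $0\le s\le\ell$, gives
\[
d_g\big(p,p\cdot(\ell v,0)\big)-\delta_i\le\int_0^\ell\Big((1+C\eta^2)|v|_g+\frac{g(A_iv,v)}{|v|_g}\Big)\big(p\cdot(sv,0)\big)\,ds .
\]
Multiply by a nonnegative test function of $p$, integrate, and let $i\to\infty$. This is allowed because right translations preserve Lebesgue measure. Then divide by $\ell$ and let $\ell\to0$. Horizontal lines are geodesics for every left-invariant metric and $g$ is continuous, so $d_g(p,p\cdot(\ell v,0))/\ell\to|v|_g$ locally uniformly. We obtain
\[
g(Av,v)\ge-C\eta^2|v|_g^2\qquad\text{almost everywhere.}
\]
Using a countable dense set of vectors $v$, we see that almost everywhere all eigenvalues of $A$ are at least $-C\eta^2$. Their sum is zero, so they are also at most $2nC\eta^2$. Finally,
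\[
\tr_{g_0}g_i'\le(1+C\eta^2)\tr_{g_0}g+2\sum_ag(A_iE_a,E_a).
\]
Integrating over $W$ and letting $i\to\infty$ gives a contradiction, for a suitable $C_3$.
\end{proof}

\noindent\textbf{\underline{\textit{Proof of Theorem \ref{optimal}:}}}

\begin{proof}
Put $\Phi_k=\tr_{g_0}g_k$. We first define the thresholds. Given $g_0,\dots,g_k$, choose $\sigma_k$ satisfying (A), and so small that $\Phi_k$ varies by at most $1$ on each $d_k$-ball of radius $3\sigma_k$. Choose a finite Borel partition $\mathcal P_k$ of $M$, refining $\mathcal P_{k-1}$, such that $\Phi_k$ varies by at most $1$ on each of its sets. Then choose $\delta_k$ satisfying (B), and small enough for Lemma \ref{mean} with $g=g_k$, $\eta=\eta_k$, $\kappa=2^{-k}$ and every $W\in\mathcal P_k$ of positive measure.

Let $(g_k)$ obey these thresholds. Lemma \ref{limit} gives the distance $d$ and property (i). Let $\bar\Phi_k$ be the conditional expectation of $\Phi_k$ with respect to $\mathcal P_k$, for the normalized measure $\mu$. By Lemma \ref{mean},
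\[
\bar\Phi_k\prod_{j<k}\big(1+C_3\eta_j^2+2^{-j}\big)^{-1}
\]
is a nonnegative supermartingale, and so it is bounded in $k$ at almost every point. The products converge because $\sum\eta_j^2<\infty$. Since $|\Phi_k-\bar\Phi_k|\le1$ almost everywhere, the compact sets
\[
K_m=\{x\in M:\ \Phi_k(x)\le m\text{ for all }k\}
\]
cover almost all of $M$.

We claim that $d$ and $d_0$ are bi-Lipschitz equivalent on $K_m$. By compactness it is enough to consider $x,y\in K_m$ with $r=d(x,y)>0$ small. Choose $k$ with $\sigma_{k+1}<r\le\sigma_k$. By \eqref{scale},
\[
r/2\le d_k(x,y)\le2r\le2\sigma_k .
\]
On the $d_k$-ball of center $x$ and radius $3\sigma_k$ we have $\Phi_k\le m+1$. The eigenvalues of $g_k$ with respect to $g_0$ come in reciprocal pairs, so on this ball
\[
(m+1)^{-1}g_0\le g_k\le(m+1)g_0 .
\]
A $d_k$-geodesic from $x$ to $y$ stays in the ball, and any horizontal curve from $x$ to $y$ has $g_k$-length at least $d_k(x,y)$ inside it. Hence $d_0(x,y)$ and $d_k(x,y)$ agree up to a factor $\sqrt{m+1}$, which proves the claim.

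By Lemma \ref{chart}, $(M,d_0)$ is covered by finitely many bi-Lipschitz images of subsets of $\Hn$. The same then holds for each $(K_m,d)$. Since $\mu$ is comparable to $\cH^Q$, the space $(M,d)$ is bi-Lipschitz $\Hn$-rectifiable.
\end{proof}

\end{document}
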